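\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,geometry,hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Zr}{Z^{\mathrm{rat}}}
\newcommand{\Zw}{Z^{\mathrm{w}}}
\newcommand{\ZD}{\mathbf{Z}_{\D}}
\newcommand{\Hair}{\operatorname{Hair}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\slt}{\mathfrak{sl}_2}
\newcommand{\bw}{\mathbf{w}}

\title{A Seifert formula and sharp genus bounds\\ for all orders of the loop expansion}
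\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the whole loop expansion of the Kontsevich integral of a knot is a perturbed Gaussian whose covariance is $(1-t)(tV-V^\top)^{-1}$, for any Seifert matrix $V$, and whose perturbation does not depend on $t$. This gives genus bounds at every loop order and for every simple Lie algebra. It also determines the span of each loop order over the knots of genus at most $g$ with a given Alexander polynomial. For the polynomials $\rho_{k,j}$ of Bar-Natan and van der Veen we obtain $\deg\rho_{k,0}\le 2kg$, extending their theorem for $k=1$. The bound is attained for every $k$, every $g$ and every Alexander polynomial of degree at most $g$. We also settle their four-part conjecture on the $\rho_{k,j}$, one part of which needs a correction.
\end{abstract}

\tableofcontents

\section{Introduction}

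The idea of this paper is to write the loop expansion of a knot as a perturbed Gaussian in which the variable $T$ occurs in the Gaussian and nowhere else. Once this is done, degrees in $T$ can be read off from a Seifert matrix, as they can for the Alexander polynomial.

To see what such a formula looks like, take a $0$-framed knot $K\subset S^3$ with a Seifert matrix $V$ of size $2g$ and set
\begin{equation}\label{eq.G}
\Delta(T)=T^{-g}\det(TV-V^\top),\qquad G(T)=(1-T)(TV-V^\top)^{-1}.
\end{equation}
For a polynomial $p$ in $x_1,\dots,x_{2g},y_1,\dots,y_{2g}$ write $\la p\ra=e^{\sum G_{ij}(T)\p_{x_i}\p_{y_j}}p\,|_{x=y=0}$. We will find polynomials $p_k\in\Q[x,y]$, of degree at most $k+1$ in $x$ and in $y$, such that the normalized colored Jones polynomials of $K$ expand as
\begin{equation}\label{eq.Jones}
J_N(K)(e^h)=\frac{1}{\Delta(T)}\big\la e^{hp_1+h^2p_2+\cdots}\big\ra,\qquad T=e^{Nh}.
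\end{equation}
At order $h^k$ at most $2k$ entries of $G$ are multiplied, and the entries of $\Delta G$ are Laurent polynomials of degree at most $g$. A genus bound at every order follows.

Our motivation is the universal invariant $\ZD$ of Bar-Natan and van der Veen \cite{BV}. They expand it in terms of knot polynomials $\rho_{k,j}$, where $k$ is the order in a parameter $\eps$, and prove $\deg\rho_{1,0}\le2g$. They expect a linear bound at higher orders, suggest $\deg\rho_{2,0}\le4g$ from their tables, and state a four-part conjecture on the $\rho_{k,j}$. We prove
\[
\deg\rho_{k,0}\le 2kg\qquad\text{for all }k\ge1
\]
in Theorem \ref{thm.genus}. Theorem \ref{thm.sharp} shows that this cannot be improved, even if the Alexander polynomial is prescribed. Theorem \ref{thm.conj} settles the conjecture.

The argument is not special to $\slt$. Our main result, Theorem \ref{thm.main}, is the analogue of \eqref{eq.Jones} for the rational lift of the Kontsevich integral constructed by Kricker and Garoufalidis \cite{Kr,GK1}. It shows that at any loop order every edge of every graph can be labelled by $t^n/\Delta(t)$ with $|n|\le g$. Theorem \ref{thm.span} is a converse: the formula accounts for all linear constraints that a Seifert matrix puts on a given loop order.

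The closest earlier result is Ohtsuki's genus bound for the $2$-loop polynomial \cite{Oh}. As far as we know, no general explicit bound was available at three or more loops; compare the discussion in \cite{LV}, where genus bounds for non-semisimple invariants are proved. Yamaguchi \cite{Ya} showed that the $n$-loop parts of the knots of genus at most $g$ with a given Alexander polynomial span a finite-dimensional space. He asked for this space, and determined it for $n=2$, $g=1$. For certain fibered knots the $\slt$ bound can be read from the leading term of the Gukov--Manolescu series \cite{OSSS}. Rationality of the $\slt$ expansion is due to Rozansky \cite{Ro}, and Bosch \cite{Bo} derived that expansion from $\ZD$. Becerra \cite{Be} proved one part of the conjecture of \cite{BV} in full and another up to second order. The tools we use are standard: the \AA rhus integral, Campbell--Hausdorff trees as in \cite{BGRT,CHM}, wheeling \cite{BLT} and claspers \cite{GGP}. The new step is the removal of $t$ from the perturbation in Section \ref{sec.main}.

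The paper is arranged as follows. Section \ref{sec.gauss} sets up contraction of diagrams. In Section \ref{sec.surgery} we turn a Seifert surface into a surgery presentation and recall the invariants computed from it. The Seifert formula is proved in Section \ref{sec.main} and its converse in Section \ref{sec.span}. We pass to Lie algebras in Section \ref{sec.Lie} and end with the results on $\ZD$ in Section \ref{sec.ZD}.

\section{Gaussians for diagrams with beads}\label{sec.gauss}

In this section we fix notation for diagrams and their contractions. Let $\Lambda\subset\Q(t)$ be the ring of rational functions without a pole at $t=1$. Write $\bar f(t)=f(t^{-1})$, and $M^*=\bar M^\top$ for matrices. The degree of a Laurent polynomial is its highest exponent, and degrees of quotients are differences of degrees.

\subsection{Contraction}

A \emph{diagram} is a uni-trivalent graph with cyclically oriented trivalent vertices. Its oriented edges carry \emph{beads} from $\Lambda$, and its \emph{legs} (univalent vertices) are colored by a finite set $Y$. We work over $\Q$ modulo the AS, IHX, linearity and holonomy relations of \cite{GK1}. Reversing an edge conjugates its bead, and the product is disjoint union.

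Colors are extended linearly to row vectors in $\Lambda^Y$: the color $fy$ stands for the color $y$ with a bead $f$ on the edge oriented towards the leg. A \emph{strut} is a component without trivalent vertices. A diagram with $2k$ trivalent vertices has \emph{order} $k$. A connected diagram of order $k$ without legs has $k+1$ loops.

\begin{definition}{\bf(Perturbations and contraction)}\\
A \emph{perturbation} is a series $e^p$, where $p$ is a rational series of connected diagrams that are not struts and have all beads equal to $1$.

Let $\Gamma=\Gamma^*$ be a $Y\times Y$ matrix over $\Lambda$ and put $\Gamma(u,v)=u\Gamma v^*$. For a series $Q$ without struts, $\la Q\ra_\Gamma$ is the sum over all ways of pairing off all its legs. A pair of legs colored $u,v$ is joined into an edge from $u$ to $v$ with bead $\Gamma(u,v)$.
\end{definition}

Contraction preserves order, so each order is a finite sum.

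\begin{lemma}{\bf(Contracting in two steps)}\label{lem.two}\\
Suppose $\Gamma=\Gamma_1+\phi\,\Gamma_2\phi^*$. Form $Q'$ from $Q$ by summing over all ways of pairing some of the legs using $\Gamma_1$, and recoloring each remaining leg $u$ by $u\phi$. Then $\la Q\ra_\Gamma=\la Q'\ra_{\Gamma_2}$. If $Q$ is a perturbation and $\Gamma_1,\phi$ have entries in $\Q$, then $Q'$ is a perturbation.
\end{lemma}
\begin{proof}
Expand each new bead into its two summands. For the last claim, a sum over gluings of an exponential is the exponential of the sum over connected gluings.
\end{proof}

Our main example is the matrix $G=G(t)$ of \eqref{eq.G}. It satisfies
\begin{equation}\label{eq.adj}
G^*=G,\qquad G(1)=0,\qquad \Delta G=t^{-g}(1-t)\adj(tV-V^\top).
\end{equation}
In particular only exponents in $[-g,g]$ occur in $\Delta G$.

Replacing $V$ by a rationally congruent matrix changes $G$ by a congruence, which can be absorbed by recoloring legs. Inverting $t$, or reversing the push-off that defines $V$, has the effect of transposing $V$. Every square matrix over a field is congruent to its transpose \cite{DI}, so none of our statements depends on these conventions.

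\subsection{The Kontsevich integral}

We follow \cite{BLT}. Let $\mathcal B$ be the algebra of diagrams with one color and no beads, and let $\chi$ be the symmetrization map from colored legs to legs on strands. Let $Z$ be the Kontsevich integral, defined with a rational even associator. Its value on the unknot is $\nu=\chi\Omega$, where $\Omega\in\mathcal B$ is an exponential of wheels.

For $D\in\mathcal B$ the operator $\p_D$ glues all legs of $D$ to some legs of its argument. The map $\Upsilon=\chi\p_\Omega$ is an algebra isomorphism, and $\Upsilon^{-1}\nu$ is $\Omega$ times a perturbation without legs. The normalized wheeled invariant is
\[
\Zw(K)=\Upsilon^{-1}Z(K)\big/\Upsilon^{-1}\nu\ \in\mathcal B .
\]
The map $\Hair$ expands beads at $t=e^x$ and replaces $x^n$ by $n$ legs attached along the edge. We write $\omega_\Delta$ for the exponential of $\Hair$ of a circle with bead $-\frac12\log\Delta(t)$.

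\section{From Seifert surfaces to surgery presentations}\label{sec.surgery}

\subsection{A disk that meets the surgery link $2g$ times}

Fix a genus $g$ Seifert surface $\Sigma$ of $K$. We begin with a standard construction.

\begin{lemma}{\bf(Adapted presentation)}\label{lem.pres}\\
There are a disk $\Sigma_0\subset S^3$ and a framed link $C=c_1\cup\dots\cup c_m$, disjoint from $U=\p\Sigma_0$, with the following properties.
\begin{enumerate}
\item For $i\le g$ the component $c_i$ meets $\Sigma_0$ twice, with opposite signs. The other components miss $\Sigma_0$.
\item For $i\le g$ let $b_i$ be the arc of $c_i$ with both ends on the positive side of $\Sigma_0$. Surgery on $C$ yields $S^3$, and turns $\Sigma_0$ tubed along $b_1,\dots,b_g$ into $\Sigma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose $g$ disjoint curves on $\Sigma$ with connected planar complement, and do surgery on them with the framing given by $\Sigma$. In the resulting manifold $M$, replace the annulus of $\Sigma$ around each curve by two meridian disks of the new solid torus. This produces a disk $\Sigma_0$. The core $c_i$ of the $i$-th new solid torus meets it twice with opposite signs, and integral surgery on the $c_i$ brings back $S^3$.

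Inside the old solid torus, the removed annulus is isotopic relative to its boundary to either of two annuli on the boundary torus. These are the tubes around the two arcs of $c_i$. Finally choose a framed link in $M$ whose surgery is $S^3$, isotope it off $\Sigma_0$ and the new solid tori, and let $c_{g+1},\dots,c_m$ be its dual.
\end{proof}

For $i\le g$ let $a_i$ be the other arc of $c_i$. For $i>g$ let $a_i$ be $c_i$ cut open at a point. Put
\[
X=\{c_1,\dots,c_m\},\qquad Y=\{a_1,\dots,a_m,b_1,\dots,b_g\}.
\]
Draw $C$ with blackboard framing so that the $2g$ intersection points lie on a horizontal line in $\Sigma_0$, the two points of each $c_i$ being adjacent. Close each arc $y\in Y$ to a knot $\hat y$ using the short segment between its ends. Let $A$ be the linking matrix of the $\hat y$, each pushed slightly to its own side of $\Sigma_0$.

Let $E$ be the $Y\times X$ matrix with $E_{a_ic_i}=1$, $E_{b_ic_i}=t$ and all other entries zero. Then
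\[
W=E^*AE
\]
is the equivariant linking matrix of $C$. Its value $W_0=W(1)$ is the ordinary linking matrix and is unimodular. Define $g\times m$ matrices by $\Pi_{ij}=\delta_{ij}$ and $B_{ij}=A_{b_ia_j}$. Multiplying out gives
\begin{equation}\label{eq.W}
W=W_0+S^\top G_0S,\qquad S=\begin{pmatrix}\Pi\\ B\end{pmatrix},\qquad G_0=\begin{pmatrix}0&t^{-1}-1\\ t-1&0\end{pmatrix},
\end{equation}
where $G_0$ has scalar blocks of size $g$.

\begin{lemma}{\bf(Recognizing the Seifert matrix)}\label{lem.V}\\
In a suitable basis of $H_1(\Sigma)$ we have $G^{-1}=G_0^{-1}+SW_0^{-1}S^\top$.
\end{lemma}
\begin{proof}
Consider the tubed disk before surgery. Write $v^+$ for the push-off of a cycle $v$ to the positive side, which is the outside of the tubes. Let $\mu_i$ be the meridian of the $i$-th tube, oriented so that $\lk(\mu_i,c_i)=1$. Let $\lambda_i$ run once along this tube and back along the short segment. Correct $\lambda_i$ by multiples of the $\mu_j$ so that $\lk(\lambda_i^+,\hat b_j)=0$ for all $j$.

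In the union of $\Sigma_0$ and the solid tubes, $\mu_i$ is null-homologous and $\lambda_i$ is homologous to $\hat b_i$. So in the basis $(\mu,\lambda)$ the form $\lk(u,v^+)$ has matrix $V_0=\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. As a cycle $c_j=\hat a_j+\hat b_j$, the second term being absent for $j>g$. Hence $\lk(\mu_i,c_j)=\Pi_{ij}$ and $\lk(\lambda_i,c_j)=B_{ij}$.

The usual formula for linking numbers after surgery now gives $V=V_0-SW_0^{-1}S^\top$. Since $G_0^{-1}=(tV_0-V_0^\top)/(1-t)$, the claim follows.
\end{proof}

\subsection{The rational invariant and its wheeled version}

We recall the invariant $\Zr$ of \cite{Kr,GK1} in the case of our presentation. Summaries can be found in \cite[\S2.1]{GK2} and \cite[\S4.1]{Ya}. We omit the matrix part of $\Zr$.

Call a series $\zeta$ of diagrams on the arcs $Y$ \emph{admissible} if
\begin{equation}\label{eq.adm}
\chi^{-1}\zeta=\exp\Big(\tfrac12\sum_{y,y'\in Y}A_{yy'}\;y\!\frown\!y'\Big)\,R
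\end{equation}
for a perturbation $R$, where $y\!\frown\!y'$ is a strut. Given such a $\zeta$, put a bead $t$ on each leg that ends on some $b_i$, join $a_i$ and $b_i$ into one strand $c_i$, and apply $\chi^{-1}$. The result $\zeta_t$ is colored by $X$. It is the exponential of struts with matrix $\frac12W$ times a series $R'$ without struts. Define
\[
\I(\zeta)=\la R'\ra_{-W^{-1}} .
\]

Now let $\zeta$ be the Kontsevich integral of the tangle formed by the arcs $Y$, with one copy of $\nu$ inserted on each $a_i$. It is admissible, because it is group-like and its strut part is given by linking numbers. By definition
\begin{equation}\label{eq.Zrat}
\Zr(K)=\kappa\,\I(\zeta),
\end{equation}
where $\kappa$ is a perturbation without legs that depends only on $W_0$. This is a group-like knot invariant. The theorem of Kricker and Garoufalidis states that
\begin{equation}\label{eq.Kricker}
\chi^{-1}Z(K)=\Omega\,\omega_\Delta\Hair\Zr(K).
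\end{equation}
We will need the three facts from which \eqref{eq.Kricker} is assembled. Write $\check Z(U\cup C)$ for $Z(U\cup C)$ with $\nu$ inserted on each $c_i$.
\begin{enumerate}
\item[(a)] $\chi^{-1}Z(K)$ is $\kappa$ times the \AA rhus integral of $\chi^{-1}\check Z(U\cup C)$ over the colors $X$.
\item[(b)] The Hopf link with one component open and the other one, $U$, symmetrized has invariant $\mathcal H=\Omega\,\Hair(\text{strand with bead }t)$, see \cite[Theorem 4]{BLT}. Cabling the open strand $2g$ times gives $\chi^{-1}\check Z(U\cup C)=\Omega\Hair\zeta_t$.
\item[(c)] For any admissible $\zeta$, the \AA rhus integral of $\Hair\zeta_t$ is $\omega_\Delta\Hair\I(\zeta)$. This is the wheels identity of \cite{Kr,GK1}: chains of hairy struts sum to $-W^{-1}$, and cycles of them sum to $-\frac12\log\det(WW_0^{-1})=-\frac12\log\Delta$.
\end{enumerate}

Quantum invariants are most easily read from $\Zw$, so we need it in the same form. Compare the twisting operation of \cite{GK2}.

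\begin{lemma}{\bf(Wheeling only changes the perturbation)}\label{lem.wheel}\\
There are an admissible $\zeta'$ and a perturbation $\kappa'$ without legs such that $\Zw(K)=\omega_\Delta\Hair\big(\kappa'\,\I(\zeta')\big)$.
\end{lemma}
\begin{proof}
Doubling the closed component of the open Hopf link gives the product of two open Hopf links. As in \cite{BLT}, this is an identity modulo link relations on the two closed components. Glue the legs of $D\in\mathcal B$ to all legs of the second closed component in all ways. On one side we get $\p_D\mathcal H$. On the other side we get $\mathcal H\cdot\Upsilon(D)$, the product being taken along the open strand.

Take $D=\Omega^{-1}$, so that $\p_D=\p_\Omega^{-1}$. Then $\Upsilon(D)$ is group-like with no strut part, and so is its $2g$-fold cable. Multiply this cable into $\zeta$ on one side of $\Sigma_0$ to obtain an admissible $\zeta'$. By (b),
\[
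\p_\Omega^{-1}\chi^{-1}\check Z(U\cup C)=\Omega\Hair\zeta'_t
\]
modulo link relations on the legs of $U$. The \AA rhus integral only glues legs colored by $X$. It therefore commutes with $\p_\Omega^{-1}$ and preserves these link relations, which vanish in $\mathcal B$. By (a) and (c) we find $\Upsilon^{-1}Z(K)=\kappa\,\Omega\,\omega_\Delta\Hair\I(\zeta')$. Now divide by $\Upsilon^{-1}\nu$.
\end{proof}

\section{The Seifert formula}\label{sec.main}

In the definition of $\I(\zeta)$ the variable $t$ occurs both in $W$ and in $R'$, since joining strands creates vertices that lie across $\Sigma_0$. Estimating degrees there directly loses too much. In this section we show that all dependence on $t$ can be moved into $G$.

\begin{theorem}{\bf(Seifert formula)}\label{thm.main}\\
Let $V$ be a Seifert matrix of $K$ of size $2g$, and let $G=(1-t)(tV-V^\top)^{-1}$. There are perturbations $P$ and $P^{\mathrm w}$, colored by $\{1,\dots,2g\}$, such that
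\[
\Zr(K)=\la P\ra_G,\qquad \Zw(K)=\omega_\Delta\Hair\la P^{\mathrm w}\ra_G .
\]
\end{theorem}

\begin{proof}
By \eqref{eq.Zrat} and Lemma \ref{lem.wheel} it suffices to show that $\I(\zeta)$ has the form $\la P\ra_G$ for every admissible $\zeta$. Let $R$ be as in \eqref{eq.adm}.

\smallskip\noindent\emph{Step 1: a single contraction.}
Joining two symmetrized strands $a,b$ is described by the Campbell--Hausdorff formula \cite[\S5]{BGRT}. One writes $\log(e^ae^b)$ as a series of rooted trees, exponentiates, and glues the leaves to the legs colored $a,b$ in all ways. The linear term $a+b$ just recolors legs.

Introduce a dual color $y^*$ for each $y\in Y$. Let $\mathcal T$ be the sum over $i\le g$ of the nonlinear Campbell--Hausdorff trees, with root colored $c_i$ and leaves colored $a_i^*$ and $t^{-1}b_i^*$. The factor $t^{-1}$ accounts for the bead $t$ on the legs ending on $b_i$. Put $Q=R\,e^{\mathcal T}$, a series colored by $\mathcal N=Y\sqcup Y^*\sqcup X$. In this block order define
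\[
\Gamma_0=\begin{pmatrix}0&1&0\\1&A&0\\0&0&0\end{pmatrix},\qquad
\phi=\begin{pmatrix}E\\AE\\1\end{pmatrix}.
\]
In forming $\zeta_t$, a leg of $R$ is either glued to a leaf or recolored by $E$. A leaf that is not glued to $R$ is glued to a strut of \eqref{eq.adm}. The other end of that strut is then glued to another leaf or recolored by $E$. The roots keep their colors. The remaining struts are recolored at both ends, which produces the Gaussian with matrix $W=E^*AE$.

Thus $R'$ is obtained from $Q$ by pairing some legs using $\Gamma_0$ and recoloring the others by $\phi$. Lemma \ref{lem.two} gives
\[
\I(\zeta)=\la Q\ra_\Gamma,\qquad \Gamma=\Gamma_0-\phi W^{-1}\phi^* .
\]

\smallskip\noindent\emph{Step 2: removing the beads from $Q$.}
The only beads in $Q$ are those in the colors $t^{-1}b_i^*$. For $i\le g$ put
\[
\sigma_i=a_i^*+t^{-1}b_i^*=\sum_{y\in Y}\bar E_{yc_i}\,y^* .
\]
Then $\sigma_i\phi$ is row $c_i$ of $E^*AE=W$. Hence for any color $v$,
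\[
\Gamma(\sigma_i,v)=\Gamma_0(\sigma_i,v)-\overline{(v\phi)_{c_i}} .
\]
For $v=y$ both terms on the right equal $\bar E_{yc_i}$. For $v=y^*$ both equal $(E^*A)_{c_iy}$. Therefore
\begin{equation}\label{eq.sigma}
\Gamma(\sigma_i,y)=\Gamma(\sigma_i,y^*)=\Gamma(\sigma_i,\sigma_j)=0,\qquad \Gamma(\sigma_i,c_j)=-\delta_{ij}.
\end{equation}
Substitute $t^{-1}b_i^*=\sigma_i-a_i^*$ in $\mathcal T$ and treat the $\sigma_i$ as new colors. Then $Q$ becomes a perturbation colored by $\mathcal N'=\mathcal N\sqcup\{\sigma_1,\dots,\sigma_g\}$. By \eqref{eq.sigma}, the new rows and columns of $\Gamma$ are constant.

\smallskip\noindent\emph{Step 3: the remaining entries of $\Gamma$.}
Put $\phi_0=\phi|_{t=1}$. Only the columns $c_1,\dots,c_g$ of $\phi$ involve $t$, and they do so linearly. So $\phi=\phi_0+(t-1)\beta\Pi$ for a rational matrix $\beta$ with $g$ columns. The matrix $\ell_0=(0\ \ \beta)$, with $2g$ columns, satisfies
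\[
\phi=\phi_0+\ell_0G_0S,\qquad \ell_0G_0\ell_0^\top=0 .
\]
Over $\Q(t)$ we compute in two ways the Schur complement of the lower right $2\times2$ blocks in
\[
\begin{pmatrix}\Gamma_0&\phi_0&\ell_0\\ \phi_0^\top&W_0&S^\top\\ \ell_0^\top&S&-G_0^{-1}\end{pmatrix}.
\]
Eliminating the third block first leaves $\left(\begin{smallmatrix}\Gamma_0&\phi\\ \phi^*&W\end{smallmatrix}\right)$, by \eqref{eq.W}. So the Schur complement is $\Gamma$. Eliminating the second block first turns the last diagonal block into $-G^{-1}$, by Lemma \ref{lem.V}. Comparing the results, on $\mathcal N$ we have
\begin{equation}\label{eq.split}
\Gamma=\Gamma_1+\ell\,G\,\ell^\top,\qquad \Gamma_1=\Gamma_0-\phi_0W_0^{-1}\phi_0^\top,\qquad \ell=\ell_0-\phi_0W_0^{-1}S^\top .
\end{equation}
Both $\Gamma_1$ and $\ell$ have entries in $\Q$. Extend $\Gamma_1$ to $\mathcal N'$ by the constants in \eqref{eq.sigma}, and extend $\ell$ by zero rows. Then $\Gamma=\Gamma_1+\ell G\ell^\top$ holds on all of $\mathcal N'$. Lemma \ref{lem.two} now turns $Q$ into a perturbation $P$ with $\la Q\ra_\Gamma=\la P\ra_G$.
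\end{proof}

Let $z_k(K)$ be the order $k$ part of $\log\Zr(K)$, that is, the $(k+1)$-loop invariant. Since $\Zr$ is group-like, its logarithm is its connected part.

\begin{corollary}{\bf(Genus bound at every loop order)}\label{cor.beads}\\
If $K$ has genus $g$, then for every $k\ge1$ the invariant $z_k(K)$ is a rational linear combination of connected trivalent graphs all of whose beads have the form $t^n/\Delta(t)$ with $|n|\le g$.
\end{corollary}
\begin{proof}
Each bead in $\la P\ra_G$ is either $1=\Delta/\Delta$ or an entry of $G$. Apply \eqref{eq.adj}.
\end{proof}

For $k=1$, eliminating one of the three edge variables of the theta graph leaves degree at most $2g$ in each of the other two. This is the bound of \cite{Oh}. The statements about $\Zr$ in this section hold for knots in integral homology spheres as well, with the same proof.

\section{Which perturbations occur}\label{sec.span}

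In this section we show that the Seifert formula is optimal. Call a diagram \emph{open} if it is colored by $\{1,\dots,2g\}$, all its beads are $1$, and each component has both a leg and a trivalent vertex. Let $\Sp_k(V)$ be the span of the connected parts of $\la D\ra_G$, where $D$ runs over the finitely many open diagrams of order $k$.

\begin{lemma}{\bf(Realizing a diagram)}\label{lem.clasper}\\
Let $\Sigma$ be a disk with $2g$ bands, with Seifert matrix $V$ in the basis of band cores. Let $D$ be an open diagram of order $k\ge1$. There are knots $K_I\subset S^3$, indexed by $I\subset\{1,\dots,2k\}$ and all with Seifert matrix $V$, such that
\[
\sum_I(-1)^{|I|}\Zr(K_I)=\pm\la D\ra_G+\text{higher order}.
\]
\end{lemma}
\begin{proof}
Place one $Y$-clasper in $S^3\setminus\Sigma$ for each trivalent vertex of $D$. For each internal edge, let the two corresponding leaves form a small $0$-framed Hopf link. For each leg colored $i$, let the corresponding leaf be a small $0$-framed meridian of band $i$. Let $K_I$ result from $\p\Sigma$ by surgery on the claspers in $I$. Such surgeries preserve linking numbers, and hence the Seifert matrix.

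The ambient manifold remains $S^3$. Indeed, a $Y$-clasper with a leaf that bounds a disk disjoint from everything else can be deleted \cite{GGP}. Forgetting $\Sigma$, this applies to the claspers at vertices adjacent to a leg. It then applies to all the others, by induction on the distance to a leg.

We use the clasper formula of \cite{GR,GK1}; see also \cite{Mo}. It says that the alternating sum vanishes in order below $k$. In order $k$ it is, up to sign, the contraction of $2k$ tripods using the equivariant linking numbers of the leaves. For curves $u,v$ in $S^3\setminus\Sigma$ the equivariant linking number is $\lk(u,v)+l_uGl_v^\top$, where $l_u$ lists the linking numbers of $u$ with the band cores \cite{PY}. So each Hopf leaf pairs only with its partner, and meridians of bands $i,j$ pair to $G_{ij}$. The contraction is therefore $\pm\la D\ra_G$.
\end{proof}

Next we attach a particular Seifert matrix to a given $g\ge1$ and a given Alexander polynomial $\Delta=1+\sum_{i=1}^gd_i(t-2+t^{-1})^i$, where $d_i\in\Z$ and $d_g=0$ is allowed. Put $f(x)=x^g+\sum_i(-1)^id_ix^{g-i}$. Let $M_f$ be the companion matrix of multiplication by $x$ on $\Z[x]/(f)$. For $0\le i,j<g$ let $H_{ij}$ be the coefficient of $x^{g-1}$ in $x^{i+j}\bmod f$. Then $H$ is symmetric and unimodular, and $HM_f=M_f^\top H$. Hence $M_fH^{-1}$ is symmetric, and
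\[
V_\Delta=\begin{pmatrix}H&1\\0&M_fH^{-1}\end{pmatrix}
\]
has $V_\Delta-V_\Delta^\top=F=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. So $V_\Delta$ is the Seifert matrix of a disk with bands. Its Alexander polynomial is $\det\big(1+(t-2+t^{-1})M_f\big)=\Delta$, and its rank is at least $2g-1$.

\begin{theorem}{\bf(The span of each loop order)}\label{thm.span}\\
Let $k,g\ge1$.
\begin{enumerate}
\item The $z_k(K)$, for $K\subset S^3$ with Seifert matrix $V$, span exactly $\Sp_k(V)$.
\item The $z_k(K)$, for $K\subset S^3$ of genus at most $g$ with Alexander polynomial $\Delta$, span exactly $\Sp_k(V_\Delta)$.
\end{enumerate}
\end{theorem}
\begin{proof}
Since $G(1)=0$, the part of $P$ without legs is $\Zr(K)|_{t=1}$. By \eqref{eq.Kricker} this is the part of $\chi^{-1}Z(K)$ without legs, which is $1$. So $P-1$ is a series of open diagrams, and $z_k(K)\in\Sp_k(V)$. The opposite inclusion follows by taking connected parts in Lemma \ref{lem.clasper}. This proves part 1.

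For part 2, stabilize all surfaces to genus $g$ and choose bases with $V-V^\top=F$. We must show $\Sp_k(V)\subset\Sp_k(V_\Delta)$. The assignment $V\mapsto F^{-1}V-\frac12$ identifies the complex matrices satisfying $V-V^\top=F$ with $\mathfrak{sp}_{2g}(\C)$. Symplectic congruence becomes conjugation, and fixing $\Delta$ amounts to fixing the characteristic polynomial.

For $\Xi=F^{-1}V_\Delta$ one computes $\Xi-\Xi^2=\mathrm{diag}(M_f,M_f^\top)$ and $\Xi\binom{v}{0}=\binom{0}{Hv}$. Since $M_f$ has a cyclic vector, so does $\Xi$. The centralizer of $\Xi-\frac12$ in $\mathfrak{sp}_{2g}$ then consists of the odd polynomials in it and has dimension $g$, so this element is regular. By Kostant's theorem \cite{Ko}, its orbit is Zariski dense among the elements with the same characteristic polynomial.

On that set of elements, $\la D\ra_G$ is a polynomial function of $V$ with values in a finite-dimensional space, by \eqref{eq.adj}. Along the dense orbit its connected part lies in $\Sp_k(V_\Delta)\otimes\C$. Hence it does so everywhere.
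\end{proof}

Applying $\Hair$ gives an explicit finite spanning set for each of the spaces asked for in \cite{Ya}. We do not have a closed formula for their dimensions.

\section{From diagrams to quantum invariants}\label{sec.Lie}

Let $\g$ be a complex simple Lie algebra with a rational invariant form and Weyl vector $\varrho$. Write $J^\g_\lambda(K)\in\Q[[h]]$ for the quantum invariant colored by the highest weight $\lambda$, normalized to be $1$ on the unknot. For each root $\alpha$ put $T_\alpha=e^{h(\lambda+\varrho,\alpha)}$.

By \cite{LM} and the Duflo isomorphism, $J^\g_\lambda(K)$ is the value of the $\g$ weight system on $\Zw(K)$ at $\lambda+\varrho$. In this evaluation, $\Hair$ of a trivalent graph of order $k$ carries a factor $h^k$. A bead $f$ acts by $f(T_\alpha)$ on the root space $\g_\alpha$ and by $f(1)$ on the Cartan subalgebra.

\begin{theorem}{\bf(Genus bound for every simple Lie algebra)}\label{thm.Lie}\\
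If $K$ has a Seifert matrix of size $2g$, then
\[
J^\g_\lambda(K)=\prod_{\alpha>0}\Delta(T_\alpha)^{-1}\,\exp\sum_{k\ge1}h^kL^\g_k ,
\]
where $L_k^\g$ is a polynomial over $\Q$, independent of $\lambda$, in the entries of the matrices $G(T_\alpha)$ for $\alpha>0$. It has total degree at most $3k$, and degree at most $2k$ in the entries of any one of these matrices. Consequently $L_k^\g\prod_{\alpha>0}\Delta(T_\alpha)^{2k}$ is a combination of monomials $\prod_{\alpha>0} T_\alpha^{n_\alpha}$ with $|n_\alpha|\le2kg$.

For $\g=\slt$, formula \eqref{eq.Jones} holds.
\end{theorem}
\begin{proof}
Apply the weight system to Theorem \ref{thm.main}. The factor $\omega_\Delta$ gives the product over the roots, and $L_k^\g$ is the value of the connected order $k$ part of $\la P^{\mathrm w}\ra_G$. Decompose each of the $3k$ edges of a graph into weight spaces.

The three weights at a vertex add up to zero, so at most two of them are $\pm\alpha$ for a given root $\alpha$. Hence at most $2k$ edges have weight $\pm\alpha$. (The same count is used in \cite{Fa} to bound denominators.) Now use \eqref{eq.adj}, which also gives $G(T_{-\alpha})=G(T_\alpha)^\top$.

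For $\slt$ take the trace form and standard root vectors $e_\pm$. Then $T_\alpha=e^{Nh}$ for the $N$-dimensional representation. A connected diagram in $\log P^{\mathrm w}$ defines an invariant polynomial in $X_1,\dots,X_{2g}\in\slt$. As $G(1)=0$, the contraction only sees its restriction to $X_i=x_ie_++y_ie_-$, and there it is the operation $\la\cdot\ra$ of \eqref{eq.Jones}.

By invariance, each monomial of this restriction has the same degree in $x$ as in $y$. So only diagrams with an even number of legs contribute, and these have integral order. A connected diagram of order $k$ has at most $2k+2$ legs. We may therefore take $p_k$ to be the value of the order $k$ part of $\log P^{\mathrm w}$.
\end{proof}

From now on $\g=\slt$. Write $L_k=L_k^{\slt}(T)$, $L_0=-\log\Delta(T)$ and $d=\deg\Delta$. By Weyl symmetry $L_k(T^{-1})=L_k(T)$, and by Theorem \ref{thm.Lie}
\begin{equation}\label{eq.L}
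\Delta^{2k}L_k\in\Q[T^{\pm1}],\qquad \deg L_k\le2k(g-d)\qquad(k\ge1).
\end{equation}

\begin{lemma}{\bf(Realization for $\slt$)}\label{lem.clasper2}\\
In Lemma \ref{lem.clasper} suppose $D$ is connected, and let $p_D(x,y)$ be its $\slt$ value as in the proof above. Then $\sum_I(-1)^{|I|}L_i(K_I)$ is $0$ for $i<k$, and is $\pm\la p_D\ra$ for $i=k$.
\end{lemma}
\begin{proof}
Grade $\mathcal B$ by minus the Euler characteristic. Wheels have grade $0$, and $\Hair$ sends trivalent graphs of order $k$ to grade $k$. The operator $\p_\Omega^{-1}-1$ raises the grade. All $K_I$ have the same $\Delta$, so Lemma \ref{lem.clasper} and \eqref{eq.Kricker} give
\[
\sum_I(-1)^{|I|}\Zw(K_I)/\omega_\Delta=\pm\Hair\la D\ra_G+\text{higher grade}.
\]
Take connected parts and apply the weight system.
\end{proof}

\section{Consequences for the invariant $\ZD$}\label{sec.ZD}

We first recall what we need from \cite[\S5.4, \S8]{BV}. The ribbon Hopf algebra $\D$ over $\Q[\eps][[\hbar]]$ has generators $\mathbf{y,b,a,x}$. Put $q=e^{\eps\hbar}$, $\mathbf A=e^{-\eps\hbar\mathbf a}$ and $\mathbf B=e^{-\hbar\mathbf b}$. The element $\mathbf t=\mathbf b-\eps\mathbf a$ is central, and
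\[
[\mathbf a,\mathbf x]=\mathbf x,\qquad[\mathbf a,\mathbf y]=-\mathbf y,\qquad \mathbf{xy}-q\mathbf{yx}=(1-\mathbf{AB})/\hbar .
\]
The $R$-matrix is $\mathbf R=\sum\frac{\hbar^{m+n}}{[m]!\,n!}\mathbf y^m\mathbf b^n\otimes\mathbf a^n\mathbf x^m$, where $[m]=\frac{1-q^m}{1-q}$, and the spinner is $(\mathbf{AB})^{1/2}$. With $T=e^{-\hbar\mathbf t}$, the center is topologically generated by $\mathbf t$ and
\[
\bw=\mathbf y\mathbf A^{-1}\mathbf x+\frac{q\mathbf A^{-1}+\mathbf AT-\frac12(1+T)(1+q)}{\hbar(q-1)} .
\]
The invariant $\ZD(K)$ is central. At $\eps=1$ and $\mathbf t=0$ it acts on the $N$-dimensional module by $J_N(K)(q)$. We take the same convention for $q$ versus $q^{-1}$ in \eqref{eq.Jones}.

Give $\mathbf y,\mathbf b,\eps$ degree $1$, give $\mathbf a,\mathbf x$ degree $0$, and give $\hbar$ degree $-1$. Then $\ZD(K)$ has degree $0$, so $\hbar$ can be suppressed by writing $\eps,\bw$ for $\eps\hbar,\hbar\bw$. The polynomials $\rho_{k,j}\in\Q[T^{\pm1}]$ of \cite{BV} are defined by
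\[
\ZD(K)=\frac1\Delta\exp\sum_{k\ge1}\eps^k\sum_{j=0}^{2k}\rho_{k,j}(K)\frac{\bw^j}{\Delta^{2k-j}} .
\]

\subsection{Main results on $\ZD$}

Put $s=T^{1/2}+T^{-1/2}$. The symmetric functions $\Delta$ and $L_i$ will be regarded as even functions of $s$. The first result expresses $\ZD$ in closed form in terms of the loop expansion, refining the comparison in \cite{Bo}.

\begin{theorem}{\bf(Structure of $\ZD$)}\label{thm.struct}
\[
\log\ZD(K)=\sum_{i\ge0}\eps^iL_i(\mathbf s),\qquad \mathbf s=s\cosh\tfrac\eps2+2T^{-1/2}\bw\sinh\tfrac\eps2 .
\]
\end{theorem}

\begin{theorem}{\bf(Genus bound at all orders)}\label{thm.genus}\\
If $K$ has genus $g$ and $d=\deg\Delta$, then for $k\ge1$ and $0\le j\le k$
\[
\deg\rho_{k,j}(K)\le2(k-j)g+j(d-1).
\]
In particular $\deg\rho_{k,0}(K)\le2kg$.
\end{theorem}

\begin{theorem}{\bf(Sharpness)}\label{thm.sharp}\\
For all $k,g\ge1$ and every Alexander polynomial $\Delta$ of degree at most $g$, there is a knot of genus $g$ with Alexander polynomial $\Delta$ and $\deg\rho_{k,0}=2kg$. If $\deg\Delta<g$, a single knot works for all $k$.
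\end{theorem}

\begin{theorem}{\bf(The conjecture of Bar-Natan and van der Veen)}\label{thm.conj}
\begin{enumerate}
\item For $j\ge1$, $\rho_{k,j}$ is determined by $\Delta$ and the $\rho_{i,0}$ with $i\le k-j$. Explicitly,
\begin{equation}\label{eq.rho}
\sum_{k\ge1}\frac{\eps^k\rho_{k,j}}{\Delta^{2k-j}}=\frac{(2T^{-1/2}\tanh\frac\eps2)^j}{j!}\,\p_s^j\Big(-\log\Delta+\sum_{i\ge1}\frac{\eps^i\rho_{i,0}}{\Delta^{2i}}\Big).
\end{equation}
\item $\rho_{k,j}=0$ for $j>k$.
\item The mirror image $\bar K$ has $\rho_{k,j}(\bar K)=(-1)^{k+j}\rho_{k,j}(K)$.
\item $\rho_{k,j}(T^{-1})=T^j\rho_{k,j}(T)$.
\end{enumerate}
Moreover $(1-T)^2$ divides every $\rho_{k,0}$.
\end{theorem}

Part 2, and part 1 for $k\le2$, are due to Becerra \cite{Be}, in a slightly different normalization. For $k=j=1$, \eqref{eq.rho} is the formula $\rho_{1,1}=\frac{2T}{1-T}\Delta'(T)$ of \cite{BV}.

Part 4 is conjectured in the September 2021 version of \cite{BV} with $(-1)^j$ in place of $T^j$. That form fails for the trefoil, where $\rho_{1,1}=-2-2T^{-1}$. It becomes true if $\rho_{k,j}$ is replaced by $(1-T)^j\rho_{k,j}$.

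\subsection{Comparing with the colored Jones polynomials}

\begin{proof}[Proof of Theorem \ref{thm.struct}]
With $\hbar$ restored,
\[
\mathbf s=(qT)^{-1/2}\big(\hbar(q-1)\bw+\tfrac12(1+T)(1+q)\big)\equiv2\pmod\hbar .
\]
Each $L_i$ is regular at $s=2$, so both sides of the claim are series in $\Q[\eps,\mathbf t,\bw][[\hbar]]$. Both have degree $0$, so it suffices to compare them at $\eps=1$.

Specialize further to $\mathbf t=\tau\in\Q$ and put $\mathbf a'=\mathbf a+\tau/2$. Then $\mathbf{AB}=e^{-2\hbar\mathbf a'}$, so neither the relations among $\mathbf x,\mathbf y,\mathbf a'$ nor the spinner depend on $\tau$. In particular the $N$-dimensional module exists for every $\tau$. With $\psi=e^{\hbar\tau\mathbf a'/2}$, the $R$-matrix is
\[
\mathbf R_\tau=e^{-\hbar\tau^2/4}\,(1\otimes\psi)\,\mathbf R_0\,(\psi^{-1}\otimes1).
\]
The scalar cancels for a $0$-framed knot. The twist by $\psi$ does not change the invariant of a long knot, as shown in \cite[\S2]{Bo}. The reason is that $\psi\otimes\psi$ commutes with $\mathbf R_0$, so the twist conjugates the braid representations by a tensor product of powers of $\psi$, which commute with the spinner. Hence $\ZD(K)$ acts by $J_N(K)(q)$ for every $\tau$.

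On the highest weight vector $\mathbf x$ acts by zero and $\mathbf A$ acts by $q^{-(N-1)/2}T^{-1/2}$. Therefore $\mathbf s$ acts by
\[
(qT)^{-1/2}(q\mathbf A^{-1}+\mathbf AT)=q^{N/2}+q^{-N/2}.
\]
By Theorem \ref{thm.Lie}, the two sides of the claim agree on all these modules.

Modulo $\hbar$ the pair $(\mathbf t,\bw)$ acts by $\big(\tau,(N^2-\tau^2-1)/4\big)$. These points are Zariski dense in the plane. So the difference of the two sides has no lowest nonzero term in $\hbar$, and must vanish.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm.genus} and \ref{thm.conj}]
Put
\[
\RR(s,\eps)=\sum_{k\ge0}\eps^k\RR_k=\sum_{i\ge0}\eps^iL_i\big(s\cosh\tfrac\eps2\big).
\]
Theorem \ref{thm.struct} says that $\log\ZD(K)=\RR\big(s+2T^{-1/2}\bw\tanh\frac\eps2,\ \eps\big)$. Setting $\bw=0$ gives $\RR_0=-\log\Delta$ and $\RR_k=\rho_{k,0}/\Delta^{2k}$ for $k\ge1$. Taylor's formula then gives \eqref{eq.rho}.

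Since $\tanh\frac\eps2$ is odd and divisible by $\eps$, for $k\ge1$ we get
\begin{equation}\label{eq.comb}
\frac{\rho_{k,j}}{\Delta^{2k-j}}\in\operatorname{span}_\Q\big\{T^{-j/2}\p_s^j\RR_i:\ 0\le i\le k-j,\ i\equiv k-j\bmod2\big\},
\end{equation}
with coefficients independent of $K$. This proves parts 1 and 2. Part 4 follows because $s$ is invariant under $T\mapsto T^{-1}$.

From $J_N(\bar K)(q)=J_N(K)(q^{-1})$ we get $L_i(\bar K)=(-1)^iL_i(K)$. The same then holds for $\RR_i$, and \eqref{eq.comb} gives part 3. Next, $\RR(2,\eps)=\log J_1(K)=0$, so $\rho_{k,0}(1)=0$. By part 4 this zero is at least double.

For the degrees, write $f(s\cosh\frac\eps2)=(\cosh\frac\eps2)^{s\p_s}f(s)$. This shows that
\begin{equation}\label{eq.RL}
\RR_k=L_k+\sum_{1\le r\le k/2}\gamma_r(s\p_s)L_{k-2r}
\end{equation}
for universal polynomials $\gamma_r$ without constant term. The operator $s\p_s$ does not raise the degree in $T$, and $\deg(s\p_sL_0)\le0$. By \eqref{eq.L}, $\deg\RR_k\le2k(g-d)$ for $k\ge1$.

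Each $\p_s$ lowers the degree by at least $\frac12$, and $\deg\p_s\RR_0\le-\frac12$. So \eqref{eq.comb} yields
\[
\deg\rho_{k,j}\le(2k-j)d+2(k-j)(g-d)-j=2(k-j)g+j(d-1).\qedhere
\]
\end{proof}

\subsection{The top coefficient}

When the Alexander polynomial does not have full degree, the extreme coefficients at all orders are tied together.

\begin{theorem}{\bf(Top coefficients)}\label{thm.top}\\
Suppose $K$ has a Seifert matrix of size $2g$ and $\deg\Delta<g$. Let $r_k$ be the coefficient of $T^{2kg}$ in $\rho_{k,0}$. Then
\[
\exp\sum_{k\ge1}r_kz^k=\sum_{n\ge0}(2n-1)!!\,(r_1z)^n .
\]
In particular $r_k$ is a positive multiple of $r_1^k$.
\end{theorem}
\begin{proof}
Since $d<g$, the correction terms in \eqref{eq.RL} have degree less than $2k(g-d)$. So $r_k$ is the coefficient of $T^{2kg}$ in $\Delta^{2k}L_k$. For the same reason only products of exactly $2k$ entries of $G$ contribute to it.

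In \eqref{eq.Jones}, a product $p_{k_1}\cdots p_{k_n}$ with $\sum k_i=k$ uses at most $k+n$ entries. Hence only $k$ copies of the quartic part of $p_1$ contribute.

By \eqref{eq.adj} the coefficient of $T^g$ in $\Delta G$ is $-\adj V$. As $\det V=0$, this matrix has the form $uv^\top$ for column vectors $u,v$. Contracting with $uv^\top$ means substituting $x=u\xi$, $y=v\eta$ and applying $\la(\xi\eta)^n\ra=n!$. The quartic part of $p_1$ becomes $c(\xi\eta)^2$ for some $c\in\Q$. Therefore
\[
\exp\sum_k r_kz^k=\sum_n\frac{(2n)!}{n!}(cz)^n,\qquad r_1=2c .
\]
Finally, $r_k$ is $c^k/k!$ times the number of connected pairings of $k$ copies of $(\xi\eta)^2$, and this number is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.sharp}]
Take $V=V_\Delta$. For a connected open diagram $D$ of order $k$, Lemma \ref{lem.clasper2} and \eqref{eq.RL} give
\[
\sum_I(-1)^{|I|}\rho_{k,0}(K_I)=\pm\Delta^{2k}\la p_D\ra .
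\]
If the right side has degree $2kg$, then by Theorem \ref{thm.genus} some $K_I$ has $\deg\rho_{k,0}=2kg$ and genus exactly $g$.

Suppose first that $d=g$. Then $V$ is invertible and $G\to-V^{-1}$ as $T\to\infty$. The matrix $V+V^\top$ has odd determinant, so $V^{-1}$ is not antisymmetric. Choose $i,j$ with $(V^{-1})_{ij}+(V^{-1})_{ji}\ne0$. Let $D$ be a strut with ends colored $i,j$, into which $k$ bubbles have been inserted. Each bubble multiplies the $\slt$ value by $\pm4$, so $\la p_D\ra=\pm4^k(G_{ij}+G_{ji})$. This has degree $0$, as required.

Now suppose $d<g$. By Theorem \ref{thm.top} it suffices to treat $k=1$. Here $V$ has rank $2g-1$, so $-\adj V=uv^\top$ with $u,v\ne0$ and $Vu=V^\top v=0$. Since $V-V^\top$ is invertible, $u$ and $v$ are linearly independent. Choose $i,j$ with $u_iv_j\ne u_jv_i$. Let $D$ be the tree with two trivalent vertices, each carrying one leg colored $i$ and one colored $j$. Then
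\[
p_D=\pm\operatorname{tr}[X_i,X_j]^2=\pm2(x_iy_j-x_jy_i)^2 .
\]
The coefficient of $T^{2g}$ in $\Delta^2\la p_D\ra$ is $\pm4(u_iv_j-u_jv_i)^2$, which is nonzero.
\end{proof}

The higher bounds do give information that the first one misses. Take $K$ from Theorem \ref{thm.sharp} with $\Delta=1$ and genus $g$. Since $\log\ZD$ is additive under connected sum, Theorem \ref{thm.conj} shows that $K\#\bar K$ has $\Delta=1$, $\rho_{1,0}=0$ and $\deg\rho_{2,0}=4g$. The Alexander polynomial and the bound of \cite{BV} say nothing about this knot, while Theorem \ref{thm.genus} shows that its genus is at least $g$.

On the other hand, the $\rho_{k,j}$ cannot detect the genus of every knot. By Theorem \ref{thm.struct} they depend only on the colored Jones polynomials, and these agree on the Conway and Kinoshita--Terasaka knots, which have different genus. We do not know whether Corollary \ref{cor.beads}, taken over all loop orders, detects the genus.

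\begin{thebibliography}{OSSS}

\bibitem[BGRT]{BGRT} D.~Bar-Natan, S.~Garoufalidis, L.~Rozansky and D.~Thurston, \emph{The \AA rhus integral of rational homology 3-spheres II: Invariance and universality}, Selecta Math. 8 (2002), 341--371.

\bibitem[BLT]{BLT} D.~Bar-Natan, T.~Le and D.~Thurston, \emph{Two applications of elementary knot theory to Lie algebras and Vassiliev invariants}, Geom. Topol. 7 (2003), 1--31.

\bibitem[BV]{BV} D.~Bar-Natan and R.~van der Veen, \emph{Perturbed Gaussian generating functions for universal knot invariants}, arXiv:2109.02057.

\bibitem[Be]{Be} J.~Becerra, \emph{On Bar-Natan--van der Veen's perturbed Gaussians}, arXiv:2302.01124.

\bibitem[Bo]{Bo} B.~Bosch, \emph{The large-color expansion derived from the universal invariant}, arXiv:2411.11569.

\bibitem[CHM]{CHM} D.~Cheptea, K.~Habiro and G.~Massuyeau, \emph{A functorial LMO invariant for Lagrangian cobordisms}, Geom. Topol. 12 (2008), 1091--1170.

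\bibitem[DI]{DI} D.~\v Z.~Djokovi\'c and K.~D.~Ikramov, \emph{A square matrix is congruent to its transpose}, J. Algebra 257 (2002), 97--105.

\bibitem[Fa]{Fa} H.~Fang, \emph{Quantum color Newton rings}, arXiv:2610.21102.

\bibitem[GGP]{GGP} S.~Garoufalidis, M.~Goussarov and M.~Polyak, \emph{Calculus of clovers and finite type invariants of 3-manifolds}, Geom. Topol. 5 (2001), 75--108.

\bibitem[GK1]{GK1} S.~Garoufalidis and A.~Kricker, \emph{A rational noncommutative invariant of boundary links}, Geom. Topol. 8 (2004), 115--204.

\bibitem[GK2]{GK2} S.~Garoufalidis and A.~Kricker, \emph{Finite type invariants of cyclic branched covers}, Topology 43 (2004), arXiv:math/0107220.

\bibitem[GR]{GR} S.~Garoufalidis and L.~Rozansky, \emph{The loop expansion of the Kontsevich integral, the null-move and $S$-equivalence}, Topology 43 (2004), arXiv:math/0003187.

\bibitem[Ko]{Ko} B.~Kostant, \emph{Lie group representations on polynomial rings}, Amer. J. Math. 85 (1963), 327--404.

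\bibitem[Kr]{Kr} A.~Kricker, \emph{The lines of the Kontsevich integral and Rozansky's rationality conjecture}, arXiv:math/0005284.

\bibitem[LM]{LM} T.~Le and J.~Murakami, \emph{The universal Vassiliev--Kontsevich invariant for framed oriented links}, Compositio Math. 102 (1996), 41--64.

\bibitem[LV]{LV} D.~L\'opez Neumann and R.~van der Veen, \emph{Genus bounds for twisted quantum invariants}, arXiv:2211.15010.

\bibitem[Mo]{Mo} D.~Moussard, \emph{Splitting formulas for the rational lift of the Kontsevich integral}, arXiv:1705.01315.

\bibitem[Oh]{Oh} T.~Ohtsuki, \emph{On the 2-loop polynomial of knots}, Geom. Topol. 11 (2007), 1357--1475.

\bibitem[OSSS]{OSSS} P.~Orland, L.~San Mart\'in Su\'arez, T.~Saunders-A'Court and J.~Svoboda, \emph{Quantum invariants and fiberedness}, preprint.

\bibitem[PY]{PY} J.~Przytycki and A.~Yasuhara, \emph{Linking numbers in rational homology 3-spheres, cyclic branched covers and infinite cyclic covers}, Trans. Amer. Math. Soc. 356 (2004), 3669--3685.

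\bibitem[Ro]{Ro} L.~Rozansky, \emph{The universal $R$-matrix, Burau representation, and the Melvin--Morton expansion of the colored Jones polynomial}, Adv. Math. 134 (1998), 1--31.

\bibitem[Ya]{Ya} K.~Yamaguchi, \emph{On the $n$-loop Kontsevich invariant of knots having the same Alexander polynomial}, arXiv:2410.20458.

\end{thebibliography}

\end{document}
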